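\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Hom}{Hom}

\title{Rank three instantons and indefinite four-manifolds}
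\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use $U(3)$ instantons to obtain a new restriction on smooth $4$-manifolds. For each $n$ we give a rational homology $3$-sphere which embeds in $S^4$, and all of whose smooth fillings without $3$-torsion in $H_1$ have $b^+$ and $b^-$ at least $n/14$. These $3$-manifolds bound $\Z/2$-homology balls, so the inequalities for indefinite manifolds that come from rank two instantons give no information about them. As applications, we find doubly slice knots whose unknotting requires arbitrarily many crossing changes of each sign, and we show that certain configurations of spheres in a closed $4$-manifold with small $b^+$ satisfy many linear relations modulo $3$. The main tool is an action of $(\Z/p)^2$ on the framed $U(p)$ instanton complex in characteristic $p$. With respect to this action, positive classes in a $4$-manifold contribute an Euler class which is not nilpotent.
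\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the following problem about instanton gauge theory.

\begin{question}\label{q:main}
Do $U(N)$ instantons with $N\geq 3$ give new information about smooth $4$-manifolds?
\end{question}

Mari\~no and Moore \cite{MM} predicted that, for manifolds of simple type, the higher rank Donaldson invariants are determined by the Seiberg--Witten invariants. Kronheimer's construction and calculations \cite{Kr} support this prediction, as does the $U(3)$ structure theorem of Daemi, Iida and Scaduto \cite{DIS}. The topological applications of rank three found in \cite{DIS} concern representations of $3$-manifold groups. The prediction is about characteristic zero. We show that in characteristic three, the framed $U(3)$ instanton homology studied in \cite{KM,DIS} leads to a new $4$-dimensional obstruction. Unless stated otherwise, manifolds are smooth, compact and oriented, and $4$-manifolds are connected.

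\subsection*{Fillings of $3$-manifolds in the $4$-sphere}

Let $Z$ be the negative definite plumbing formed from a chain of five $(-2)$-spheres and one $(-3)$-sphere which meets the middle sphere of the chain. Its boundary $M$ is, up to orientation, the double branched cover of the pretzel knot $P(3,3,-3)$, which is the knot $9_{46}$. This knot is doubly slice \cite{Su}. Hence $M$ embeds in $S^4$, and so does
\[
Y_n=\#^n(M\#-M).
\]

\begin{theorem}\label{thm:fillings}
If $W$ is a $4$-manifold with boundary $Y_n$, and $H_1(W;\Z)$ has no $3$-torsion, then
\[
b^+(W)\geq \frac n{14}\qquad\text{and}\qquad b^-(W)\geq \frac n{14}.
\]
\end{theorem}

The linear rate is optimal, as $Y_n$ has a simply connected filling with $b^\pm=6n$. The theorem is special to the smooth category: $Y_n$ bounds simply connected topological $4$-manifolds which are definite of either sign.

Donaldson's diagonalization theorem shows that $W$ is indefinite. The difficulty is to go further, because the usual cobordism maps vanish after one connected sum with $S^2\times S^2$. Large lower bounds for $b^\pm$ with no spin hypothesis were recently obtained by Daemi, Liu and Miller Eismeier \cite{DLM}, building on Fr\o yshov's mod $2$ instanton homology \cite{Fr}. Those bounds are given by invariants of $\Z/2$-homology cobordism. No such invariant can prove Theorem \ref{thm:fillings}. Indeed, $Y_n$ bounds a rational ball with first homology $(\Z/3)^{2n}$, which is a $\Z/q$-homology ball for every prime $q\neq3$. The same ball shows that the hypothesis on $3$-torsion is necessary.

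Let $K_n$ be the connected sum of $n$ copies of $9_{46}$ and $n$ copies of its mirror image.

\begin{cor}\label{cor:knots}
Every sequence of crossing changes that unknots the doubly slice knot $K_n$ contains at least $n/28$ changes of each sign.
\end{cor}

\noindent Concordance invariants, which are the usual source of signed bounds of this kind, vanish on $K_n$.

\subsection*{Configurations of spheres}

Disjoint rational curves on an algebraic surface often satisfy divisibility relations, which can be found by comparing their number with $b_2$; see for example \cite{Be}. For the configuration $Z$ we prove that $b^+$ alone forces such relations.

\begin{theorem}\label{thm:codes}
Let $X$ be a closed $4$-manifold with $H_1(X;\F_3)=0$ which contains $n$ disjoint copies of $Z$, embedded preserving orientation. Then the space of linear relations in $H_2(X;\F_3)$ among the $6n$ spheres has dimension at least $n-14\,b^+(X)$.
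\end{theorem}

\noindent The corresponding statement for topological embeddings is false, already in blowups of $\CP^2$.

\subsection*{The Heisenberg action on framed instanton homology}

Let $p$ be an odd prime. The framed $U(p)$ instanton complex of $Y$ is defined using $Y\#T^3$. It has a symmetry group $\Gamma\cong(\Z/p)^2$, which acts on $\Hom(\pi_1(Y),SU(p))$ through conjugation by the Heisenberg group. Two properties of $\Gamma$ are essential for us. First, it fixes no non-zero vector in $\mathfrak{su}(p)$. As a result, the obstruction space $H^+(W)\otimes\mathfrak{su}(p)$ of the trivial connection has non-zero equivariant Euler class, however large $b^+(W)$ is. Second, the representations fixed by $\Gamma$ are the central ones. This is how $p$-torsion enters.

From these properties we derive an inequality for $b^+$ in each odd prime rank, Theorem \ref{thm:criterion}. Its hypothesis is that a combination of central connections is a boundary in a range of Chern--Simons values. We verify this for $M$ in rank three. All the Floer complexes involved are defined using irreducible connections.

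Several of the ingredients are borrowed. The use of torsion classes to control indefinite manifolds is the idea of \cite{Fr,DLM}, and the Chern--Simons filtration was applied to cobordisms in \cite{FS2,Da,NST}. Our Borel construction follows Hutchings \cite{Hu} and Seidel and Smith \cite{SS}. The rank two count on $M$ uses the orbifold argument of Fintushel and Stern \cite{FS1,FS2}, and we pass to $M\#T^3$ using the cobordism from the connected sum theorem \cite{Fu}, \cite[\S7.4]{Do}.

The constant $14$ is unlikely to be sharp. We expect a version of Theorem \ref{thm:fillings} for every odd prime $p$, with $P(p,p,-p)$ in place of $9_{46}$, but we prove it only for $p=3$. We also do not know whether the method separates rank three from rank two on integer homology spheres.

\medskip
\noindent\textbf{Outline}\;\; Section \ref{sec:strategy} recalls the framed complex and states the two main technical results, Theorems \ref{thm:criterion} and \ref{thm:M}. The first is proved in Section \ref{sec:equivariant}. Section \ref{sec:M} describes the flat connections on $M$ and its instantons of small energy, and Section \ref{sec:differential} uses these to prove the second. The results stated above are deduced in Section \ref{sec:applications}.

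\section{Background and general strategy}\label{sec:strategy}

Fix an odd prime $p$ and a rational homology sphere $Y$. All chain complexes have coefficients in $\F_p$. We use the transversality, compactness, gluing and orientation results for $U(p)$ instantons from \cite{Kr,KM}.

Write $T^3=T^2\times S^1$ and $Y^\#=Y\#T^3$. Equip $Y^\#$ with the $U(p)$-bundle that is trivial over $Y$, and over $T^3$ is pulled back from a bundle of degree one on $T^2$. Connections have fixed determinant and are taken modulo gauge transformations of determinant one. The words \emph{flat} and \emph{instanton} refer to the adjoint connection. Energy is normalized so that the basic instanton on $S^4$ has energy $1$.

There is a unique flat connection on $T^2$. Its holonomies generate the Heisenberg group of order $p^3$, and its adjoint local system is acyclic. There are $p$ flat connections $\tau_0,\dots,\tau_{p-1}$ on $T^3$, distinguished by a central holonomy along $S^1$, and $\tau_0$ extends over $T^2\times D^2$. They are irreducible and non-degenerate, and their Chern--Simons values differ by multiples of $1/p$. The flat connections on $Y^\#$ are
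\[
\rho\#\tau_j,\qquad \rho\in\Hom(\pi_1(Y),SU(p)),\quad 0\leq j<p;
\]
see \cite[\S4.1]{KM} and \cite[\S8]{DIS}. Let $H$ be the group of characters of $\pi_1(Y)$ of order dividing $p$. For $\chi\in H$ write $\theta_\chi$ for the central representation $\chi^{\oplus p}$, and also for $\chi^{\oplus p}\#\tau_0$. These are non-degenerate. Put $\theta=\theta_1$.

We pass to the infinite cyclic cover of the configuration space, on which the Chern--Simons functional $\ell$ is real valued. Fix a lift of $\theta$, and normalize $\ell$ so that $\ell(\theta)=0$ and an instanton on $\R\times Y^\#$ from $\alpha$ to $\alpha'$ has energy $\ell(\alpha')-\ell(\alpha)$. The critical values of $\ell$ are called \emph{levels}. There are finitely many modulo $\Z$. We use the same normalization on $Y$, so that the level of $\rho\#\tau_j$ lies in $\ell(\rho)+\frac1p\Z$, and in $\ell(\rho)+\Z$ if $j=0$.

Choose a small regular holonomy perturbation which vanishes near the $\theta_\chi$. Let $C$ be the resulting Floer complex on the cover. It has a $\Z$-grading with $\gr(\theta)=0$, and is finite dimensional in each degree. Each generator lies near a component of the space of flat connections, and we assign to it the level of that component. The differential does not decrease levels, so we may define
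\[
C[s,t]=C_{\geq s}/C_{>t}.
\]
The complex $C[s,s]$ is a direct sum over the components of level $s$. The summand for a Morse--Bott orbit of $SU(p)$ computes the homology of that orbit, up to a shift of grading. Continuation maps between sufficiently small perturbations respect all this structure.

Tensoring with $\chi\in H$ preserves the Chern--Simons functional modulo $\Z$, since $\chi$ and the first Chern class are supported on different summands. Thus $H$ acts on the cover preserving $\ell$. The index of a path depends only on its topological energy and its adjoint limits, so this action also preserves the grading. Therefore $H$ acts on the graded groups $H_*(C[s,t])$. From now on $\theta_\chi$ denotes the generator of level $0$ and degree $0$.

\begin{definition}
Let $\varepsilon>0$. We say that $\theta$ is \emph{$\varepsilon$-inessential} if there are $c_\chi\in\F_p$, with $c_1\neq0$, such that $\sum_{\chi\in H}c_\chi\theta_\chi$ is a boundary in $C[-\varepsilon,0]$.
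\end{definition}

\begin{theorem}\label{thm:criterion}
Suppose $Y$ bounds a simply connected negative definite $4$-manifold. Suppose also that, in rank $p$, the generator $\theta$ is $\varepsilon$-inessential, and that there is no level in $(0,a)$, where $a>0$. If $W$ is a $4$-manifold whose boundary is the disjoint union of $n$ copies of $-Y$, and $H^1(W;\F_p)=0$, then
\[
(p^2-1)\,b^+(W)\geq\frac{a}{a+\varepsilon}\,n .
\]
\end{theorem}

\begin{theorem}\label{thm:M}
Let $Y=M$ and $p=3$. Then $\theta$ is $\frac1{12}$-inessential, and there is no level in $(0,\frac19)$.
\end{theorem}

Combining these gives the statement from which all our applications follow.

\begin{cor}\label{cor:main}
If the boundary of $W$ is the disjoint union of $n$ copies of $-M$, and $H^1(W;\F_3)=0$, then $b^+(W)\geq n/14$.
\end{cor}

To prove Theorem \ref{thm:criterion}, we attach to $W$ a class of degree $(p^2-1)b^+(W)$ in the cohomology of $\Gamma$. Localization shows that it is non-zero. On the other hand, the hypothesis on $\theta$ allows us to modify a representing cochain at each boundary component, so that the component either raises the level or uses up a unit of cohomological degree. Positivity of energy limits how often the first alternative can occur.

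\section{The equivariant complex}\label{sec:equivariant}

Let $\Gamma=H^1(T^2;\Z/p)$. It acts on connections over $Y^\#$ by tensoring with flat line bundles. The twist of the flat connection on $T^2$ by an element of $\Gamma$ is its conjugate by an element of the Heisenberg group. This identifies $\Gamma$ with the image of that group in $PU(p)$, and $\Gamma$ acts on $\rho\#\tau_j$ by conjugating $\rho$. The action lifts to the cover, preserving $\ell$ and fixing each $\theta_\chi$. As $\Gamma$ has odd order, it is compatible with the orientations of all the moduli spaces below.

\subsection{Euler classes}

The complexification of $\fg=\mathfrak{su}(p)$ is the sum of the $p^2-1$ non-trivial characters of $\Gamma$. The ring $H^*(B\Gamma;\F_p)$ is free over a polynomial subring on two generators of degree two, and the Euler class
\[
e=e(\fg)\in H^{p^2-1}(B\Gamma;\F_p)
\]
is a product of non-zero linear forms in these generators. In particular, $e$ is not a zero divisor.

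Let $s$ be an oriented $\Gamma$-equivariant Fredholm section of index $-d$ with compact zero set. Let $E'$ be a closed $(d+1)$-connected manifold with a free $\Gamma$-action and an invariant Morse--Smale pair, and write $C_*(E')$ for its Morse complex. Choose a small generic equivariant family of perturbations of $s$ parametrized by $E'$. Counting zeros over the $d$-dimensional unstable manifolds gives an invariant cocycle on $C_*(E')$. Its class is the equivariant Euler number
\[
\eu(s)\in H^d(E'/\Gamma;\F_p)=H^d(B\Gamma;\F_p).
\]

\begin{lemma}\label{lem:localization}
If no zero of $s$ is fixed by $\Gamma$, then $\eu(s)=0$. If exactly one zero is fixed, and the derivative there is injective with cokernel $\fg^{\oplus b}$, then $\eu(s)=\pm e^b$.
\end{lemma}

\begin{proof}
By equivariant finite dimensional reduction (see \cite{CMS}), we may replace $s$ by a section over a finite dimensional $\Gamma$-manifold $U$. Then $\eu(s)$ is the integral over $U$ of a compactly supported equivariant class, the pullback of the Thom class.

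Every proper subgroup of $\Gamma$ is cyclic, and so fixes a non-zero vector in $\fg$. If no zero is fixed, we can therefore shrink $U$ so that it is covered by finitely many invariant open sets, each having an equivariant map to $\fg\setminus0$. The class $e$ vanishes on each of these, so a power of $e$ vanishes on $U$. This power annihilates $\eu(s)$, whence $\eu(s)=0$.

In the second case the fixed zero is isolated and contributes the Euler class of its cokernel, up to sign. The other zeros contribute nothing, by the first case.
\end{proof}

\subsection{The Borel construction}

Let $W$ be as in Theorem \ref{thm:criterion}, and put $d=(p^2-1)b^+(W)$. Let $E=S^{2k+1}\times S^{2k+1}$ with its standard free $\Gamma$-action, where $2k>d$. Fix an invariant Morse--Smale pair on $E$. Choose a $\Gamma$-equivariant family $\{\pi_y\}_{y\in E}$ of holonomy perturbations, small together with its first derivative in $y$, and vanishing near the $\theta_\chi$. For a critical point $x\in E$, let $C_x$ be the complex $C$ defined by $\pi_x$. Set
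\[
\mathcal C=\bigoplus_x C_x,
\]
where a generator $\alpha\in C_x$ has degree $\ind(x)+\gr(\alpha)$. The differential counts pairs $(\gamma,A)$ modulo translation. Here $\gamma$ is a downward gradient line in $E$, and $A$ solves the instanton equation on $\R\times Y^\#$ perturbed at time $t$ by $\pi_{\gamma(t)}$.

This is the Floer complex of a family, as in \cite{Hu,SS}. Since $\Gamma$ acts freely on $E$, equivariance does not interfere with transversality. One chooses regular perturbations at one critical point in each orbit, and then a generic equivariant extension. There are no reducibles, and the index loss $4p$ excludes bubbling from the moduli spaces of dimension at most one. Thus $\mathcal C$ is a complex of $\F_p[\Gamma]$-modules. On $C_x$ its differential is that of $C_x$, plus terms over critical points of smaller index.

Broken gradient lines in $E$ have bounded length. Hence, for small enough perturbations, the differential does not decrease levels. The same applies to the cobordism maps below. The required smallness may depend on $n$, which is fixed. The generators $\theta_\chi\in C_x$, for a given $\chi$, span a summand $C_*(E)\theta_\chi$ of the level zero complex $\mathcal C[0,0]$.

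\begin{lemma}\label{lem:cycle}
For any $c_\chi\in\F_p$ there is an equivariant chain map $\Psi:C_*(E)\to\mathcal C_{\geq0}$ of degree zero whose level zero part is $x\mapsto\sum_\chi c_\chi\, x\theta_\chi$.
\end{lemma}

\begin{proof}
Let $Z_Y$ be a simply connected negative definite filling of $Y$. The boundary sum $Z_Y\natural(T^2\times D^2)$ fills $Y^\#$, and $\Gamma$ acts on its connections. Attach a cylindrical end. Define $\Psi_1(x)$ by counting pairs consisting of a parametrized gradient line $\gamma:\R\to E$ starting at $x$, and an instanton perturbed on the end by $\pi_{\gamma(t)}$. We include a small generic perturbation on a compact region which depends equivariantly on $\gamma(0)$. The usual description of the ends of the one-dimensional moduli spaces shows that $\Psi_1$ is an equivariant chain map.

Up to a small error, the energy of a solution is the level of its limit. So $\Psi_1$ takes values in $\mathcal C_{\geq0}$. The filling has exactly one flat connection. It has limit $\theta$, and it is regular because $b_1(Z_Y)=b^+(Z_Y)=0$. There is thus one solution of level zero over each $\gamma$, and it is isolated only when $\gamma$ is constant. The level zero part of $\Psi_1$ is therefore $x\mapsto x\theta$, for a suitable choice of orientation.

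Changing the identification of the adjoint bundles along the boundary by $\chi$ gives in the same way a map $\Psi_\chi$ with level zero part $x\mapsto x\theta_\chi$. Take $\Psi=\sum c_\chi\Psi_\chi$.
\end{proof}

Let $\Gamma$ act diagonally on $\mathcal C^{\otimes n}$ and on $C_*(E)^{\otimes n}=C_*(E^n)$. The level of a tensor product of generators is the sum of their levels.

\begin{lemma}\label{lem:cocycle}
There is an invariant cocycle $z:\mathcal C^{\otimes n}\to\F_p$ of degree $d$ which vanishes on all generators of positive level, and for which
\[
[z\circ\Psi^{\otimes n}]=\pm c_1^n\,e^{b^+(W)}\in H^d(B\Gamma;\F_p).
\]
\end{lemma}

\begin{proof}
Let $P$ be a sphere with $n$ holes. In each of $W$ and $T^2\times P$, choose a tree joining an interior point to the $n$ boundary components. Remove neighborhoods of the two trees and glue the complements. The result $W^\#$ has boundary $n$ copies of $-Y^\#$, and its fundamental group is $\pi_1(W)*\pi_1(T^2\times P)$. The bundle and the $\Gamma$-action extend over $W^\#$.

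Attach $n$ incoming cylindrical ends. For generators $\alpha_i\in C_{x_i}$, define $z(\alpha_1\otimes\cdots\otimes\alpha_n)$ by counting tuples $(\gamma_1,\dots,\gamma_n,A)$. Here $\gamma_i:(-\infty,0]\to E$ is a gradient half-line starting at $x_i$, and $A$ is an instanton with limits $\alpha_i$, perturbed on the $i^{\rm th}$ end by $\pi_{\gamma_i(t)}$. Its homotopy class is determined by requiring the topological energy to be $-\sum\ell(\alpha_i)$. We include a small generic perturbation on a compact region which depends equivariantly on $(\gamma_i(0))\in E^n$. Then $z$ is an invariant cocycle, and it vanishes in positive level by positivity of energy.

Since $\Psi$ takes values in $\mathcal C_{\geq0}$, only its level zero part contributes to $z\circ\Psi^{\otimes n}$. Fix $\chi_1,\dots,\chi_n$, and consider the restriction of $z$ to $\bigotimes_i C_*(E)\theta_{\chi_i}$. The solutions counted have nearly zero energy. Along the ends they stay near the $\theta_{\chi_i}$, where the perturbations $\pi_y$ vanish. Thus this restriction represents $\eu(s)$, where $s$ is the unperturbed instanton equation on $W^\#$ with energy zero and limits $\theta_{\chi_i}$.

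A flat connection on $T^2\times P$ with all limits $\tau_0$ is pulled back from $T^2$. The zero set of $s$ is therefore the compact space
\[
\{\rho\in\Hom(\pi_1(W),SU(p))\;\mid\;\rho\text{ restricts to }\theta_{\chi_i}\text{ on the }i^{\rm th}\text{ end}\},
\]
on which $\Gamma$ acts by conjugation. The Heisenberg group acts irreducibly on $\C^p$, so a fixed point is central. As $H^1(W;\F_p)=0$, the only possible fixed point is the trivial representation, and it occurs exactly when every $\chi_i$ is trivial.

The adjoint local system on $T^2\times P$ is acyclic, and $b_1(W)=0$. By Mayer--Vietoris, the deformation complex at the trivial representation has $H^0=H^1=0$ and obstruction space $H^+(W)\otimes\fg$, with $\Gamma$ acting on the second factor. In particular the index is $-d$, so $z$ has degree $d$. The formula now follows from Lemma \ref{lem:localization}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
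Choose the $c_\chi$ as in the definition of $\varepsilon$-inessential, and let $\Psi$ be given by Lemma \ref{lem:cycle}. The component $\Psi_x$ of $\Psi(x)$ in $C_x$ is a cycle of $C_x$, and its image in $C_x[-\varepsilon,0]$ is the boundary $\sum c_\chi\theta_\chi$. Hence there is $K(x)\in C_x$ of level at least $-\varepsilon$ such that $\Psi_x-\partial_xK(x)$ has positive level, and so has level at least $a$. Here $\partial_x$ is the differential of $C_x$. Choose $K(x)$ for one critical point in each orbit, and extend equivariantly.

The map $\Psi'=\Psi-\partial K-K\partial$ is equivariantly homotopic to $\Psi$. It has the form
\[
\Psi'(x)=u(x)+v(x),
\]
where $u(x)\in C_x$ has level at least $a$, while $v(x)$ has level at least $-\varepsilon$ and lies over critical points of index less than $\ind(x)$. In particular, $v(x)=0$ if $\ind(x)=0$.

By Lemma \ref{lem:cocycle}, the invariant cocycle $z\circ(\Psi')^{\otimes n}$ represents a non-zero class. So there are critical points $x_1,\dots,x_n$ of total index $d$ such that $z$ is non-zero on some term in the expansion of $\bigotimes_i(u(x_i)+v(x_i))$. Suppose this term has $j$ factors of type $v$. Each of them requires $\ind(x_i)\geq1$, so $j\leq d$. The term has level at least $(n-j)a-j\varepsilon$, and this number cannot be positive. Thus $d\geq j\geq na/(a+\varepsilon)$.
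\end{proof}

\section{Flat connections and instantons on $M$}\label{sec:M}

For the rest of the paper $p=3$ and $\zeta=e^{2\pi i/3}$. Let $\Sigma$ be the orbifold sphere with three cone points $q_1,q_2,q_3$ of order three, and let
\[
L=\cO(-q_1+q_2+q_3),\qquad \deg L=\tfrac13 .
\]
The disk bundle $Z_0$ of $L^{-1}$ is a negative definite orbifold whose minimal resolution is $Z$. Its three singular points are cones on lens spaces of order three, two with one orientation and one with the other. We have
\[
\pi_1(M)=\langle x_1,x_2,x_3,h\mid h\text{ central},\ x_1^3=h^{-1},\ x_2^3=x_3^3=h,\ x_1x_2x_3=1\rangle .
\]
The orbifold fundamental group of $Z_0$ is the Euclidean triangle group $\Delta=\pi_1(M)/\langle h\rangle$. The group $H\cong(\Z/3)^2$ consists of all the characters of $\pi_1(M)$. Let $\omega\in H$ send each $x_i$ to $\zeta$. The corresponding cover of $M$ is a circle bundle of degree $\pm1$ over a torus. Thus $\ker\omega$ has two generators with commutator $h$, and its image in $\Delta$ is the translation subgroup $\Z^2$.

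\subsection{Representations}

We use two standard facts. First, if $U$ is a unitary representation of $\Delta$ with no invariant vector, then $H^1(M;U)=H^1(\Delta;U)$, and this space has dimension
\begin{equation}\label{eq:h1}
\dim U-\textstyle\sum_i\dim U^{x_i}.
\end{equation}
Second, a representation of $\Delta$ defines a flat orbifold connection on $Z_0$. Its Chern--Simons invariant on $M$ is therefore the sum of those on the three lens spaces.

There is exactly one irreducible $SU(2)$ representation $Q$ of $\pi_1(M)$ up to conjugacy. Indeed, the irreducible representations of $\Delta$ have dimension one or three, so $Q(h)=-1$. Each $Q(x_i)$ is then a non-central cube root of $-1$, and has trace $1$. These traces determine $Q$, and they are realized in the binary tetrahedral group. By \eqref{eq:h1}, $Q$ is non-degenerate. Since $\ad Q$ factors through $\Delta$, its $SO(3)$ Chern--Simons invariant $\pm4\ell(Q)$ lies in $\frac13\Z$. Hence $\ell(Q)\in\frac1{12}\Z$. The abelian $SU(2)$ representations have levels in $\frac13\Z$. Put
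\[
\beta=Q\oplus1.
\]

\begin{prop}\label{prop:flat}
Up to conjugacy, every $SU(3)$ representation of $\pi_1(M)$ is of one of the following types.
\begin{enumerate}
\item[(i)] $\chi\otimes(1\oplus\delta\oplus\delta^{-1})$, where $\chi,\delta\in H$ and $\delta\neq\omega^{\pm1}$. These have $H^1(M;\ad)=0$ and level in $\frac13\Z$.
\item[(ii)] A representation of $\Delta$ induced from a character of $\Z^2$. These have level $\pm\frac13$ modulo $\Z$.
\item[(iii)] $\chi\otimes\beta$, where $\chi\in H$. These have level $\ell(Q)$ modulo $\Z$.
\item[(iv)] An irreducible representation with $h\mapsto\zeta^{\pm1}$. These have $H^1(M;\ad)=0$ and level in $\frac19\Z$. There are at most three conjugacy classes for each sign.
\end{enumerate}
\end{prop}

\begin{proof}
As $H$ has exponent three, any three characters with trivial product have the form $\chi,\chi\delta,\chi\delta^{-1}$. If $\delta\notin\{1,\omega^{\pm1}\}$, then exactly one $\delta(x_i)$ equals $1$, so $H^1(M;\delta)=0$ by \eqref{eq:h1}. This gives (i). If $\delta=\omega^{\pm1}$, the representation is induced from $\Z^2$. So is every irreducible three-dimensional representation of $\Delta$. The induced representations form a connected family containing $1\oplus\omega\oplus\omega^{-1}$, whose level is $\pm(\frac13+\frac13-\frac13)$. This gives (ii).

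An irreducible summand of dimension two can be twisted by a character to have determinant one, which gives (iii).

In the remaining case the representation is irreducible, and $h$ is a non-trivial scalar in $SU(3)$. The two generators of $\ker\omega$ then map to generators of a Heisenberg group of order $27$, uniquely up to conjugacy. By Schur's lemma, any two extensions to $\pi_1(M)$ differ by a power of $\omega$. The adjoint representation factors through $\Delta$ and has no $\Z^2$-invariant vector, so its cohomology vanishes. Its Chern--Simons invariant is $6\ell$, so $6\ell\in\frac13\Z$. Finally, the image is a finite $3$-group, so $\ell\in\Z[\frac13]$. Together these give $\ell\in\frac19\Z$.
\end{proof}

\subsection{Instantons of energy $1/12$}

We compute indices on the ruled orbifold $S=Z_0\cup Z_\infty$, where $Z_\infty$ is the disk bundle of $L$. Note that $b_1(Z_\infty)=0$ and $b^+(Z_\infty)=1$. Let $D\subset Z_0$ be the zero section. The sheaf of sections of $L^{-1}$ has degree $-2$ on the underlying sphere, so its Euler characteristic is $-1$. The restriction sequences for $D$ give
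\begin{equation}\label{eq:chi}
\chi(\cO_S)=1,\qquad \chi(\cO_S(D))=0,\qquad \chi(\cO_S(-D))=0 .
\end{equation}
On a K\"ahler orbifold surface, the operator $d^*\oplus d^+$ coupled to a complex bundle $F$ has complex index $-\chi(F)-\chi(F^*)$. On cylindrical ends we use exponentially decaying forms. With this convention, gluing along a non-degenerate flat connection adds the indices of the two pieces and the dimension of $H^0$; see \cite[Ch.~3]{Do}.

We also need perturbations of the following kind. Suppose a moduli space of trajectories on $\R\times M$ is compact modulo translation. Center each trajectory at the time when half its energy has been used. By compactness and unique continuation, there is a finite dimensional reduction of the equation whose perturbation terms depend only on the restriction of the connection to a fixed finite segment about this time, and are supported in that segment. We call small gauge equivariant perturbations of this form \emph{local}. A local perturbation can also be used on a $4$-manifold with an end modeled on $M$, cut off so that it acts only when the segment is far along the end.

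\begin{prop}\label{prop:ranktwo}
We have $\ell(Q)\equiv-\frac1{12}\pmod \Z$. Modulo translation, the space of $SU(2)$ instantons of energy $\frac1{12}$ from $Q$ to the trivial connection is compact, has expected dimension zero, and has signed count $\pm1$.
\end{prop}

\begin{proof}
All $SU(2)$ levels lie in $\frac1{12}\Z$, so a trajectory of energy $\frac1{12}$ can neither break nor bubble. This gives compactness. After a local perturbation, we may assume these trajectories are regular.

Attach a cylindrical end to $Z_0$. Consider instantons on the $SO(3)$ orbifold bundle $\cO(D)\oplus\R$, with trivial limit and energy $-D^2/4=\frac1{12}$. By \eqref{eq:chi}, the real index of this bundle on $S$ is $-2$. The trivial connection on $Z_\infty$ has index $-6$. The moduli space on $Z_0$ therefore has dimension $-2+6-3=1$.

Since $\Delta$ has no subgroup of index two, every reducible connection splits off a trivial real line. The orbifold line bundles on $Z_0$ which are trivial on $M$ are the powers of $\cO(D)$. The value of the energy then shows that there is exactly one reducible. Its normal operator has complex index one. After a small perturbation, the moduli space is an oriented $1$-manifold whose only boundary point is this reducible.

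A bubble needs energy at least $\frac13$, even at an orbifold point. So an end of the moduli space consists of a flat connection on $Z_0$ together with a trajectory of energy $\frac1{12}$. This trajectory must start at $Q$, since the abelian levels lie in $\frac13\Z$. There is at least one end, which proves the assertion about $\ell(Q)$.

The flat extension of $\ad Q$ over $Z_0$ is unique and has trivial stabilizer. Its deformation complex is acyclic, by \eqref{eq:h1} and duality on $\Sigma$. The bundle obtained by gluing it to a trajectory of energy $\frac1{12}$ does not depend on the trajectory, so it is always $\cO(D)\oplus\R$. Hence the ends correspond bijectively to the trajectories modulo translation, compatibly with orientations. Their signed count is $\pm1$.
\end{proof}

For $\chi\in H$, let $\cM_\chi$ be the space of $SU(3)$ instantons of energy $\frac1{12}$ on $\R\times M$ from $\beta$ to $\theta_\chi$, framed at $-\infty$ and taken modulo translation. The stabilizer of $\beta$ in $PU(3)$ is a circle, and it acts on $\cM_\chi$ by changing the framing.

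\begin{prop}\label{prop:rankthree}
After a local perturbation, $\cM_\chi$ is empty for $\chi\neq1$, and $\cM_1$ is a finite set of regular points with signed count $\pm1$.
\end{prop}

\begin{proof}
By Propositions \ref{prop:flat} and \ref{prop:ranktwo}, there is no $SU(3)$ level in $(-\frac1{12},0)$. So $\cM_\chi$ is compact. The circle acts freely except at connections which split compatibly with $\beta=Q\oplus1$. The rank one summand of such an instanton is flat, and hence trivial. Thus there are fixed points only if $\chi=1$, and they are the instantons of Proposition \ref{prop:ranktwo}.

At a fixed point the deformation operator splits according to $\mathfrak{su}(3)=\mathfrak{su}(2)\oplus\R\oplus\C^2$. The second summand contributes nothing once the framing is included. We claim that the operator on $\C^2$ has index zero.

Let $S'=Z_0'\cup Z_\infty$ be obtained from $S$ by giving $D$ an orbifold structure of order two. Then $Q$ extends to a flat $SU(2)$ connection on $Z_0'$. Its cohomology with coefficients in $\C^2$ vanishes, because $h$ acts as $-1$. Glue together this connection, the instanton, and the trivial connection on $Z_\infty$. By the proof of Proposition \ref{prop:ranktwo}, the resulting $SU(2)$-bundle $F$ has adjoint bundle $\cO(D)\oplus\R$. The orbifold fundamental group of $S'$ is $\Delta$, so a lift to $SU(2)$ is unique. Therefore
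\[
F\cong\cO(\tfrac12D)\oplus\cO(-\tfrac12D).
\]
The two summands push forward to $\cO_S$ and $\cO_S(-D)$. By \eqref{eq:chi}, $\chi(F)=1$, and the complex index on $S'$ is $-2$. The piece $Z_0'$ contributes $0$, the piece $Z_\infty$ contributes $-4$, and gluing along the trivial connection contributes $2$. The index on the cylinder is thus $-2+4-2=0$, as claimed.

It follows that $\cM_1$ has expected dimension zero. So does every $\cM_\chi$, as the energy and the adjoint limits are the same. Now perturb equivariantly in three steps. First make the $SU(2)$ instantons regular in the fixed locus. Next make the complex linear normal operator invertible at each of these finitely many points, which is possible as its index is zero. Finally perturb generically where the circle acts freely. A zero-dimensional manifold has no free circle orbits, so only the fixed points remain. The normal operators are complex, so the signs of these points agree with their $SU(2)$ signs up to an overall sign.
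\end{proof}

\section{The differential in rank three}\label{sec:differential}

We now take $Y=M$ in Section \ref{sec:strategy}, and put $\varepsilon=\frac1{12}$. By Propositions \ref{prop:flat} and \ref{prop:ranktwo}, the levels of $M^\#$ lie in
\begin{equation}\label{eq:levels}
\tfrac19\Z\;\cup\;\left(-\tfrac1{12}+\tfrac13\Z\right).
\end{equation}
In particular, there is none in $(-\varepsilon,0)$ or in $(0,\frac19)$. We divide the components of level zero into three classes:
\begin{enumerate}
\item[(A)] the points $\theta_\chi$;
\item[(B)] the other components of the form $\rho\#\tau_0$;
\item[(C)] the components of the form $\rho\#\tau_j$ with $j\neq0$.
\end{enumerate}

\begin{lemma}\label{lem:boundary}
There is a chain $c\in C[-\varepsilon,0]$ with $\partial c=\pm\theta+u$, where $u\in C[0,0]$ is a cycle supported on the components of class {\rm(B)}.
\end{lemma}

\begin{proof}
Let $V:M\sqcup T^3\to M^\#$ be the $1$-handle cobordism, with cylindrical ends attached. Choose a path which runs from the $M$ end, through the handle, to the $T^3$ end. For a connection with incoming limits $\beta$ and $\tau_0$, parallel transport along this path gives a point of $PU(3)/U(1)$, where $U(1)$ is the stabilizer of $\beta$. Fix a generic point $b$ of this space.

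For a generator $\alpha$ of $C[-\varepsilon,0]$, let $\cN(\alpha)$ be the space of perturbed instantons on $V$ with limits $\beta,\tau_0,\alpha$, with topological energy $\ell(\alpha)+\varepsilon$, and with parallel transport $b$. On the $M$ end we use the local perturbation of Proposition \ref{prop:rankthree}. All these connections are irreducible, so a further small perturbation on a compact region makes the spaces $\cN(\alpha)$ regular.

The energy is too small for bubbling or for a non-constant trajectory on $\R\times T^3$. A trajectory that breaks off at the $M$ end uses all the energy, up to a small error. What remains is then close to a flat connection on $V$ with limit $\tau_0$. So breaking at an incoming end occurs only when $\alpha$ has level zero and is of class (A) or (B).

Suppose $\alpha=\theta_\chi$. The remaining flat connection on $V$ is then unique and regular, and its limit on $M$ is $\theta_\chi$. The gluing parameter at this limit ranges over $PU(3)$, and it acts on the parallel transport by translation. Fixing the parallel transport therefore leaves precisely a trajectory on $\R\times M$ framed at $\beta$. By gluing along a non-degenerate flat connection \cite[Ch.~4]{Do}, these ends of $\cN(\theta_\chi)$ correspond to the points of $\cM_\chi$. In particular $\cN(\theta)$ has dimension one, and in general
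\[
\dim\cN(\alpha)=1-\gr(\alpha).
\]

Define $c=\sum\#\cN(\alpha)\,\alpha$, where the sum is over the generators of degree one which either have level $-\varepsilon$ or are of class (C). The spaces counted here are compact.

Let $\alpha'$ be a generator of degree zero which is not of class (B). A trajectory on $\R\times M^\#$ that ends at $\alpha'$ and stays in this range of levels starts either at level $-\varepsilon$ or in the same component as $\alpha'$. A component of class (A) has only one generator. So the ends of $\cN(\alpha')$ that come from breaking at the outgoing end are counted by the coefficient of $\alpha'$ in $\partial c$. If $\alpha'$ has level $-\varepsilon$ or is of class (C), there are no other ends, and this coefficient is zero. If $\alpha'=\theta_\chi$, the coefficient is $\pm\#\cM_\chi$. Proposition \ref{prop:rankthree} now gives $\partial c=\pm\theta+u$, with $u$ of class (B). Since $\partial c$ and $\theta$ are cycles, so is $u$.
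\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}]
The assertion about levels follows from \eqref{eq:levels}. By Lemma \ref{lem:boundary}, the class $\pm\theta+[u]$ lies in the kernel of the $H$-equivariant map
\[
H_0(C[0,0])\longrightarrow H_0(C[-\varepsilon,0]).
\]
Let $\mathrm N=\sum_{\chi\in H}\chi\in\F_3[H]$. The class $\mathrm N\theta$ is a combination of the $\theta_\chi$ in which $\theta$ has coefficient one. So it suffices to show that $\mathrm N[u]=0$.

By Proposition \ref{prop:flat}, a component $R$ of class (B) is a Morse--Bott orbit of type (i) with $\delta\neq1$, or of type (iv). In the first case $R$ is the flag manifold of $\C^3$, and it is preserved by $\delta\in H$. In the second case $R\cong PU(3)$, and $R$ is preserved by a non-trivial element of $H$ because its $H$-orbit has at most three members. The respective Poincar\'e polynomials over $\F_3$ are
\[
1+2t^2+2t^4+t^6\qquad\text{and}\qquad(1+t+t^2+t^3+t^4+t^5)(1+t^3).
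\]
Thus in both cases an element $g\in H$ of order three acts on the degree zero homology of the summand for $R$, and this is an $\F_3$-vector space of dimension at most two. The operator $g-1$ is nilpotent, so on this space
\[
1+g+g^2=(g-1)^2=0 .
\]
As $\mathrm N$ is a multiple of $1+g+g^2$, it annihilates the component of $[u]$ in $R$. This holds for every $R$, which completes the proof.
\end{proof}

\section{Topological applications}\label{sec:applications}

The embedding $M\subset S^4$ divides the sphere into two rational balls. By Mayer--Vietoris and Alexander duality, each has first homology $\Z/3$, and $H_1(M;\Z)$ surjects onto it. Let $B$ be the one with oriented boundary $M$. A boundary sum of copies of $B$ and $-B$ is the rational ball filling of $Y_n$ mentioned in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:fillings}]
Surgery on loops kills the free part of $H_1(W;\Z)$ without changing its torsion or $b^\pm(W)$. So we may assume $H_1(W;\F_3)=0$. Attach $3$-handles along the connected sum spheres, so that the boundary becomes $n$ copies of $M$ and $n$ copies of $-M$. Cap each copy of $M$ with $-B$. The resulting manifold has the same $b^+$ as $W$, and its first homology is a quotient of that of $W$. Corollary \ref{cor:main} gives $b^+(W)\geq n/14$. Since $Y_n\cong-Y_n$, the same argument applies to $-W$.
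\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
We use the construction of Cochran and Lickorish \cite{CL}. Suppose an unknotting sequence has $u_+$ changes of one sign and $u_-$ of the other. Each change is realized by $\pm1$ surgery on a crossing circle having linking number zero with the knot, and the framing is determined by the sign of the change. Start from the standard disk in $B^4$ and attach the corresponding $2$-handles. We obtain a null-homologous disk bounded by $K_n$ in a $4$-manifold with boundary $S^3$ and signature $\pm(u_+-u_-)$.

The double cover $W$ branched over this disk has boundary $Y_n$. It is obtained from $B^4$ by attaching $2(u_++u_-)$ two-handles, so it is simply connected. As $K_n$ has signature zero, the $G$-signature theorem gives $\sigma(W)=\pm2(u_+-u_-)$. Thus $b^+(W)$ and $b^-(W)$ are $2u_+$ and $2u_-$ in some order, and Theorem \ref{thm:fillings} applies.
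\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codes}]
Let $r$ be the dimension of the space of relations. This space projects injectively onto some set of $r$ coordinates. After discarding at most $r$ copies of $Z$, we are therefore left with $m\geq n-r$ copies whose spheres are independent in $H_2(X;\F_3)$. We may assume $m>0$. Let $A$ be the union of these copies, and let $W$ be the closure of its complement. Since $H_3(X;\F_3)=0$, duality and excision give
\[
H^1(W;\F_3)\cong H_3(X,A;\F_3)\cong\ker\big(H_2(A;\F_3)\to H_2(X;\F_3)\big)=0 .
\]
By Corollary \ref{cor:main}, $n-r\leq m\leq14\,b^+(W)=14\,b^+(X)$.
\end{proof}

It remains to justify the statements about the topological category. The linking form of $M$ is $\langle\frac13\rangle\oplus\langle\frac23\rangle$. It is isomorphic to its negative, and it is presented by the odd definite lattice $\langle3\rangle\oplus A_2$. By Boyer's realization theorem \cite{Bo}, each of $M$ and $-M$ bounds simply connected topological $4$-manifolds with intersection forms $\pm(\langle3\rangle\oplus A_2)$. Boundary sums of these give definite fillings of $Y_n$ of either sign.

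Gluing $Z$ to the negative definite filling of $-M$ gives a closed simply connected topological manifold $X_0$ with $b^+=0$ and $b^-=9$. For even $n$, Freedman's classification identifies $\CP^2\#nX_0$ with $\CP^2\#9n\overline{\CP}{}^2$. This manifold contains $n$ disjoint topologically embedded copies of $Z$ with simply connected complement, so their spheres satisfy no relation modulo $3$. For $n>14$, Theorem \ref{thm:codes} shows that these homology classes are not represented by any smooth configuration of the same kind, in any smooth structure.

\begin{thebibliography}{DLM}

\bibitem[Be]{Be} A. Beauville, \emph{Sur le nombre maximum de points doubles d'une surface dans $\mathbf P^3$ $(\mu(5)=31)$}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers (1979), Sijthoff \& Noordhoff, 1980, 207--215.

\bibitem[Bo]{Bo} S. Boyer, \emph{Realization of simply-connected 4-manifolds with a given boundary}, Comment. Math. Helv. 68 (1993), 20--47.

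\bibitem[CL]{CL} T. Cochran and W. B. R. Lickorish, \emph{Unknotting information from 4-manifolds}, Trans. Amer. Math. Soc. 297 (1986), 125--142.

\bibitem[CMS]{CMS} K. Cieliebak, I. Mundet i Riera and D. Salamon, \emph{Equivariant moduli problems, branched manifolds, and the Euler class}, Topology 42 (2003), 641--700.

\bibitem[Da]{Da} A. Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020), 2827--2886.

\bibitem[DIS]{DIS} A. Daemi, N. Iida and C. Scaduto, \emph{Rank three instantons, representations and sutures}, arXiv:2402.10448.

\bibitem[DLM]{DLM} A. Daemi, X. Liu and M. Miller Eismeier, \emph{Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem[Do]{Do} S. K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge Tracts in Mathematics 147, Cambridge University Press, 2002.

\bibitem[Fr]{Fr} K. Fr\o yshov, \emph{Mod 2 instanton homology and 4-manifolds with boundary}, preprint, 2023.

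\bibitem[FS1]{FS1} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985), 335--364.

\bibitem[FS2]{FS2} R. Fintushel and R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. 61 (1990), 109--137.

\bibitem[Fu]{Fu} K. Fukaya, \emph{Floer homology of connected sum of homology 3-spheres}, Topology 35 (1996), 89--136.

\bibitem[Hu]{Hu} M. Hutchings, \emph{Floer homology of families I}, Algebr. Geom. Topol. 8 (2008), 435--492.

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011), 835--918.

\bibitem[Kr]{Kr} P. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005), 59--112.

\bibitem[MM]{MM} M. Mari\~no and G. Moore, \emph{The Donaldson--Witten function for gauge groups of rank larger than one}, Comm. Math. Phys. 199 (1998), 25--69.

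\bibitem[NST]{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024), 4699--4761.

\bibitem[SS]{SS} P. Seidel and I. Smith, \emph{Localization for involutions in Floer cohomology}, Geom. Funct. Anal. 20 (2010), 1464--1501.

\bibitem[Su]{Su} D. W. Sumners, \emph{Invertible knot cobordisms}, Comment. Math. Helv. 46 (1971), 240--256.

\end{thebibliography}
\end{document}
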